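\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\Cliff}{\operatorname{Cliff}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\FT}{\operatorname{FT}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Frob}{\operatorname{Fr}}

\begin{document}

\title{On the gonality of curves over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

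The gonality $\gon(C)$ of a curve $C$ over a field $k$ is the least
degree of a nonconstant $k$-morphism $C\to\PP^1$. If $k$ is
algebraically closed and $C$ has genus $g$, the existence theorem of
Brill--Noether theory (\cite{KlL}) gives $\gon(C)\le(g+3)/2$. If
$k=\F_q$, a theorem of F.~K.~Schmidt gives $\gon(C)\le g+1$. The problem
of finding better bounds is posed in \cite[\S4.2]{TVN}, and Castryck and
Tuitman (\cite[\S2.1]{CT}) expect the truth to be close to $g/2$. The
best bound we know of in the literature is due to Faber, Grantham and
Howe (\cite{FGH}). They prove that $\gon(C)\le g$ for $g\ge5$, and ask
whether the value $g$ is attained for given $g$ and $q$.

In this paper we lower the coefficient of $g$, with $q$ held fixed. We
prove (Theorem \ref{thm:main}) that every curve of genus $g$ over $\F_q$
satisfies
\[
\gon(C)\le\Bigl(\frac{17}{20}+\frac{5}{\log_2q}\Bigr)g+22 .
\]
The coefficient is less than $1$ for $q\ge2^{34}$, in every
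characteristic. Over each such field the question of \cite{FGH}
therefore has a negative answer for all large $g$. For Petri general
curves we replace $17/20$ by the optimal constant $1/2$ (Theorem
\ref{thm:petri}). We do not reach $1/2$ for all curves, and we obtain
nothing new for $q\le 2^{33}$.

On an arbitrary curve the variety of pencils of degree $d$ may be
reducible and of excess dimension, and Frobenius may permute its
components. We work instead with the variety $Y_d$ of pairs of effective
divisors $(D,E)$ with $\deg D=d$ and $D+E$ canonical. It is a local
complete intersection, so its shifted constant sheaf is perverse. If
$\gon(C)>d$, the rational points of $Y_d$ are easy to count and none of
them is singular. Thus the part of low weight of the constant sheaf can
be removed without changing the count.

In Section \ref{sec:weights} we show that the part of low weight has
small support. Our main tool (Theorem \ref{thm:weights}) bounds the
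weight and the support of each constituent in terms of the Clifford
index of a divisor $2G$. It comes from Deligne's integrality theorem,
applied to a Fourier transform. The facts on special divisors needed to
exploit it are proved in Section \ref{sec:curves}.

In Section \ref{sec:count} we evaluate the trace formula for the
remaining quotient. It disagrees with the direct count when $d$ is large.
As in the work of Shende--Tsimerman (\cite{ST}) and Sawin (\cite{Sa}) on
theta divisors, the passage to fixed $q$ requires Betti numbers which
are at most exponential in $g$. Upper bounds for the number of rational
special divisors, with exponential constants, were obtained by
Khuri-Makdisi (\cite{KM}).

\section{Curves and their special divisors}\label{sec:curves}

Throughout, $k=\F_q$ has characteristic $p$, and $C$ is a smooth
projective geometrically connected curve over $k$ of genus $g$. Until
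\S\ref{sec:gonality} we assume that $g\ge4$.

\subsection{Divisors}
We write $K$ for a canonical divisor, $C_d$ for the $d$-th symmetric
power of $C$, and we put
\[
r=g-1,\qquad n=2g-2,\qquad \PP=|K|\cong\PP^r .
\]
Divisors, line bundles and irreducible components are taken over
$\bar k$. A divisor is called rational if it is defined over $k$. A
rational divisor $D$ with $h^0(D)\ge2$ gives $\gon(C)\le\deg D$. By
Schmidt's theorem every curve over $k$ has a rational divisor of degree
one (\cite[Ch.~5]{St}). Hence its gonality is at most its genus plus one.

The Clifford index of a line bundle $L$ is
\[
\Cliff(L)=\deg L-2h^0(L)+2=\Cliff(K-L).
\]

\subsection{Large special linear systems}
We use Castelnuovo's bound, which holds in every characteristic
(\cite[\S2]{Ra}), in the following form.

\begin{thm}\label{thm:castelnuovo}
Let $\mu\ge1$. A nondegenerate integral curve of degree $\lambda+1$ in
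$\PP^{\mu+1}$ has $\lambda\ge\mu$, and its geometric genus is at most
$\sum_{i\ge1}\max(0,\lambda-i\mu)$.
\end{thm}

\begin{prop}\label{prop:clifford}
Suppose that $\gon(C)>\frac45g+22$. If $h^0(L)$ and $h^1(L)$ are both at
least $\frac{g}{10}+2$, then $\Cliff(L)\ge\frac{3}{10}g-1$.
\end{prop}

\begin{proof}
Suppose that $\Cliff(L)<\frac3{10}g-1$. Exchanging $L$ and $K-L$ if
necessary, we may assume that $\deg L\le g-1$. Put $\mu=h^0(L)-2$, and
let $\lambda+1$ be the degree of the moving part of $|L|$. Then
\[
\mu\ge\tfrac1{10}g,\qquad \lambda<g,\qquad
\lambda-2\mu<\tfrac3{10}g,\qquad\text{hence}\quad\lambda<5\mu .
\]
Let $e$ be the degree of the map defined by $|L|$ onto its image. Let
$\lambda'+1$ and $g'$ be the degree and the geometric genus of the image.
We have $\mu\le\lambda'\le\lambda/e$, so $e\le4$.

If $e=1$, at most four terms of Castelnuovo's sum are nonzero. Thus $g$
is at most one of the numbers
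\[
\lambda-\mu,\qquad
\tfrac12\lambda+\tfrac32(\lambda-2\mu),\qquad
3(\lambda-2\mu),\qquad 4(\lambda-2\mu)-2\mu .
\]
Each of them is less than $g$, which is absurd.

If $e=2$, then $\lambda'<\mu+\frac3{20}g\le\frac52\mu$. Therefore
$g'\le\max(\lambda'-\mu,\,2\lambda'-3\mu)<\frac15g$. If $e$ is $3$ or
$4$, then $\lambda'<2\mu$, so $g'\le\lambda'-\mu$ and
$eg'\le\lambda-3\mu<\frac15g$. In both cases Lemma \ref{lemma:descent}
below gives $\gon(C)\le\frac45g+22$, contrary to our assumption.
\end{proof}

\begin{lemma}\label{lemma:descent}
Suppose that $F=\bar k(C)$ has a subfield $F'\supset\bar k$ of genus $g'$
and index $e\le4$. Then $\gon(C)\le teg'+22$, where $t=2$ for $e\le3$ and
$t=3$ for $e=4$.
\end{lemma}

\begin{proof}
Put $F_1=F'$. As long as some $\operatorname{Gal}(\bar k/k)$-conjugate of
$F'$ is not contained in $F_i$, let $F_{i+1}$ be the compositum of $F_i$
with such a conjugate. The indices $e_i=[F:F_i]$ form a strictly
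decreasing chain of divisors of $e$. So the process stops at a Galois
stable field $F_s$ with $s\le t$.

Let $g_i$ be the genus of $F_i$. The Castelnuovo--Severi inequality
(\cite[Theorem 3.11.3]{St}), multiplied by $e_{i+1}$, reads
\[
e_{i+1}g_{i+1}\le e_ig_i+eg'
+e_{i+1}\Bigl(\frac{e_i}{e_{i+1}}-1\Bigr)\Bigl(\frac{e}{e_{i+1}}-1\Bigr)
\le e_ig_i+eg'+9 .
\]
Hence $e_sg_s\le teg'+18$. The field $F_s$ descends to $k$. This gives a
$k$-morphism of degree $e_s$ from $C$ to a curve of genus $g_s$, and
Schmidt's bound yields $\gon(C)\le e_s(g_s+1)\le teg'+22$.
\end{proof}

\begin{cor}\label{cor:h}
If $\gon(C)>\frac45g+22$, every linear system of degree at most $g-1$ has
dimension at most $\frac7{20}g$.
\end{cor}

\begin{proof}
For $\deg L\le g-1$ we have $h^1(L)\ge h^0(L)$. So either
$h^0(L)-1<\frac g{10}+1\le\frac7{20}g$, or Proposition
\ref{prop:clifford} gives $2(h^0(L)-1)\le g-1-(\frac3{10}g-1)$.
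\end{proof}

\subsection{Canonical divisors with double points}
For $0\le b\le g-1$ let
\[
T_b=\{(G,R)\in C_b\times C_{n-2b}\mid 2G+R\in|K|\}.
\]

\begin{prop}\label{prop:double}
Suppose that every linear system of degree at most $g-1$ has dimension
at most $h$. Then $\dim T_b\le g-b+h$.
\end{prop}

\begin{proof}
We use descending induction on $b$. Let $Z$ be an irreducible component
of $T_b$ and let $Z'$ be its image in $C_{n-2b}$. Multiplication by $2$
on the Jacobian is finite, so every fiber of $Z\to Z'$ lies in a finite
union of linear systems of degree $b$. If $\dim Z'\le1$, then
$\dim Z\le1+h$ and we are done. This covers the case $b=g-1$.

Suppose that $\dim Z'\ge2$. We claim that $Z'$ contains a nonreduced
divisor. Otherwise $C^{n-2b}$ contains a complete variety of dimension at
least two on which the coordinates are everywhere distinct. This variety
contains an irreducible complete curve on which the first coordinate has
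a constant value $z$. The other coordinates map that curve to the affine
curve $C\setminus\{z\}$. So they are constant too, which is impossible.

The nonreduced divisors form a hypersurface in the smooth variety
$C_{n-2b}$. Hence the pairs of the form $(G,2z+R')$ form a subset of $Z$
of dimension at least $\dim Z-1$. The map $(G,z,R')\mapsto(G+z,R')$ to
$T_{b+1}$ is finite. Therefore $\dim Z\le\dim T_{b+1}+1$.
\end{proof}

\section{The variety of residual divisors}\label{sec:weights}

\subsection{Perverse sheaves}
We use $\Ql$-sheaves, $\ell\ne p$, and refer to \cite{BBD} for perverse
sheaves and weights. Cohomology is always geometric, $\Frob$ is the
geometric Frobenius, and absolute values are taken in a fixed complex
embedding. We write $B(\cF)$ for the total dimension of the cohomology
of a complex $\cF$, and $\chi(\cF)$ for its Euler characteristic.

We recall three facts. First, if $\cF\in{}^pD^{\ge0}$ and $H$ is the zero
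locus of a section of a line bundle, then $\cF|_H[-1]\in{}^pD^{\ge0}$. It
follows that $\Ql[m]$ is perverse on a local complete intersection of
dimension $m$. Second, on an affine variety $H^i_c(\cF)=0$ for $i<0$ and
$\cF\in{}^pD^{\ge0}$. Third, if $\cF$ has weights $\ge w$ on a proper
variety, then $H^i(\cF)$ has weights $\ge w+i$.

\subsection{Rational points and cohomology in low degrees}
For $0\le d\le g-1$ let
\[
Y_d=\{(D,E)\in C_d\times C_{n-d}\mid D+E\in|K|\}
\]
be the fiber over $K$ of the addition map
$C_d\times C_{n-d}\to\Pic^n$. For $d=g-1$ this is the Riemann--Roch
correspondence of Bressler and Brylinski (\cite[\S4.1]{BB}).

The map $\pi:Y_d\to\PP$, $(D,E)\mapsto D+E$, is finite. Moreover $Y_d$ is
cut out in $C_d\times\PP$ by the $d$ equations $\omega|_D=0$. So it is a
local complete intersection of dimension $r$, and
\[
\cQ_d=\Ql[r]
\]
is a perverse sheaf on $Y_d$ of weights $\le r$. Let $W_\bullet$ be its
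weight filtration. Note that $W_{r-1}\cQ_d$ vanishes on the smooth locus.

\begin{prop}\label{prop:points}
A point $(D,E)$ of $Y_d$ is smooth if $h^0(\gcd(D,E))=1$. If $\gon(C)>d$,
then all rational points of $Y_d$ are smooth, and
\[
\#Y_d(k)=\#C_d(k)\cdot(1+q+\dots+q^{g-d-1}).
\]
\end{prop}

\begin{proof}
The annihilator of the image of the differential of the addition map is
\[
H^0(K-D)\cap H^0(K-E)=H^0(K-\operatorname{lcm}(D,E))\cong H^0(\gcd(D,E)).
\]
So the tangent space to $Y_d$ has dimension $g-2+h^0(\gcd(D,E))$. This
proves the first claim. If $\gon(C)>d$ and $(D,E)$ is rational, then
$h^0(\gcd(D,E))=1$. Also $h^0(D)=1$, so $h^0(K-D)=g-d$, for every
$D\in C_d(k)$.
\end{proof}

The next statement is a Lefschetz theorem in the spirit of \cite{FL}. Its
proof reads Martens' theorem as a smallness property of the Abel--Jacobi
map, as was done in \cite[\S2.4]{BB} in degree $g-1$.

\begin{prop}\label{prop:lefschetz}
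For $i<g-2$ there is a Frobenius equivariant isomorphism
\[
H^i(Y_d)\cong\bigoplus_{v\ge0}H^{i-2v}(C_d)(-v).
\]
\end{prop}

\begin{proof}
Let $u:C_d\to\Pic^d$ be the Abel--Jacobi map. The locus where
$h^0(L)=h+1\ge1$ has dimension at most $d-2h$ (\cite{Mar}). Indeed, in
any characteristic its tangent space annihilates
$H^0(L)\cdot H^0(K-L)$, a space of dimension at least
$h^0(L)+h^1(L)-1=g-d+2h$. Thus $u$ is semismall and $Ru_*\Ql[d]$ is
perverse.

Choose a rational effective divisor $N=z_1+\dots+z_m$ with $m\ge2g$. Put
$N_a=z_1+\dots+z_a$ and
\[
Z_a=\{(D,E)\in C_d\times C_{n-d+a}\mid D+E\sim K+N_a\},
\]
so that $Z_0=Y_d$. The projection $f_a:Z_a\to C_{n-d+a}$ is the base
change of $u$ along $E\mapsto K+N_a-E$. For $a=m$ the latter map is
smooth, so $Rf_{m*}\Ql[g-2+m]$ is perverse.

Adding $z_a$ to $E$ identifies $Z_{a-1}$ with the preimage in $Z_a$ of
the divisor $\{E\ge z_a\}$ of $C_{n-d+a}$. By proper base change and
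descending induction,
\[
Rf_{a*}\Ql[g-2+a]\in{}^pD^{\ge0}\qquad\text{for all }a.
\]
The complement of $\{E\ge z_a\}$ is a symmetric power of an affine curve,
hence affine. Therefore $H^i_c(Z_a\setminus Z_{a-1})=0$ for $i<g-2+a$.
It follows that the restriction $H^i(Z_m)\to H^i(Y_d)$ is bijective for
$i<g-2$. The embedding $Y_d\to Z_m$ is defined over $k$, and $Z_m$ is a
projective bundle over $C_d$ with fibers of dimension at least $g-1$.
\end{proof}

\subsection{The weight filtration}
The following estimate is the heart of the paper. It holds for every
curve.

\begin{thm}\label{thm:weights}
Let $\Sigma$ be an irreducible component of the support of
$\Gr^W_{r-j}\cQ_d$. Then there is an effective divisor $G$, of degree
$b\le d$, such that
\[
j\le h^0(2G)-1,\qquad
j+\dim\Sigma\le r-\Cliff(2G),\qquad
\dim\Sigma\le\dim T_b .
\]
\end{thm}

\begin{proof}
We first reduce to the case where $D\le E$ along $\Sigma$. Let $(D,E)$ be
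a geometric generic point of $\Sigma$. Write $D=D_1+D_2$ and $E=E_1+E_2$.
Here $D_1$ and $E_1$ are supported on the points whose multiplicity in
$D$ is at most their multiplicity in $E$, and $D_2$ and $E_2$ on the
other points. Let $b$ be the degree of $D_1+E_2=\gcd(D,E)$.

Let $Z$ be the scheme of quadruples of effective divisors, of the same
degrees as $D_1,D_2,E_1,E_2$, whose sum lies in $|K|$. It has finite maps
to $Y_d$ and to $Y_b$, which send $z=(D_1,D_2,E_1,E_2)$ to
\[
(D_1+D_2,\,E_1+E_2)\qquad\text{and}\qquad(D_1+E_2,\,E_1+D_2).
\]
Addition of divisors is \'etale at pairs with disjoint supports, so both
maps are \'etale at $z$. The weight filtration commutes with \'etale
pullback. Hence the closure $\Sigma'$ of the image of $z$ in $Y_b$ is a
component of the support of $\Gr^W_{r-j}\cQ_b$, and
$\dim\Sigma'=\dim\Sigma$. All points of $\Sigma'$ have the form
$(G,G+R)$ with $(G,R)\in T_b$. This proves the third inequality.

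For the rest of the proof we replace $k$ by a finite extension over which
$\Sigma'$ is defined. Let $V=H^0(K)$ and
\[
\widehat Y=\{(G,\omega)\in C_b\times V\mid \omega|_G=0\}.
\]
Away from $C_b\times\{0\}$ this is a $\mathbb G_m$-torsor over $Y_b$. It
has dimension $g$ and is cut out by $b$ equations. So
$\widehat\cQ=(\Ql)_{\widehat Y}[g]$ is a perverse sheaf on $C_b\times V$.
It has a simple constituent $\cS$ of weight $g-j$ whose support is the
cone $\widehat\Sigma$ over $\Sigma'$.

Let $S$ be the image of $\Sigma'$ in $C_b$. Let $G$ be a general point of
$S$, and put $s=\dim S$ and $c=h^0(K-2G)$. The fiber of $\widehat\Sigma$
over $G$ lies in $H^0(K-2G)$. Therefore
\begin{equation}\label{eq:dim}
\dim\Sigma\le s+c-1 .
\end{equation}

Let $\FT$ be the Fourier transform from $C_b\times V$ to
$C_b\times V^\vee$, relative to $C_b$. It is an exact equivalence on
perverse sheaves, it commutes with base change, and it sends pure objects
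of weight $w$ to pure objects of weight $w+g$ (\cite[\S2]{KaL}). Thus
$\FT(\cS)$ is a simple constituent of $\FT(\widehat\cQ)$, of weight
$2g-j$. Let $\delta$ be the dimension of its support. We bound $\delta$
from both sides.

The restriction of $\cS$ to $\{G\}\times V$ is nonzero and supported on
$H^0(K-2G)$. Its transform is therefore nonzero and invariant under
translation by the annihilator of $H^0(K-2G)$, which has dimension $g-c$.
This holds for general $G\in S$, so
\[
\delta\ge s+g-c .
\]

The stalk of $\FT(\widehat\cQ)$ at a point $(G',\xi)$ is, up to shift,
the compactly supported cohomology of the vector space $H^0(K-G')$ with
coefficients in the Artin--Schreier sheaf defined by $\xi$. It is either
zero or a shift of $\Ql(-h^0(K-G'))$, and $h^0(K-G')\ge g-b$. So the Tate
twist $\FT(\widehat\cQ)(g-b)$ is integral, that is, the Frobenius
eigenvalues on its stalks are algebraic integers. By Lemma
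\ref{lemma:integral} below, $\FT(\cS)(g-b)$ is integral as well. On a
dense open subset of its support it is a lisse sheaf of weight
$2b-j-\delta$, placed in degree $-\delta$. A nonzero algebraic integer
has norm at least one in absolute value, so this weight is nonnegative:
\[
\delta\le 2b-j .
\]

Comparing the two bounds and using Riemann--Roch, we find
\[
j+s\le 2b-g+c=h^0(2G)-1 .
\]
This gives the first inequality. Together with \eqref{eq:dim} it gives
$j+\dim\Sigma\le2b-g+2c-1$. This is the second inequality, because
$\Cliff(2G)=2(g-b-c)$.
\end{proof}

\begin{lemma}\label{lemma:integral}
On a variety over a finite field, the simple constituents of an integral
perverse sheaf are integral.
\end{lemma}

\begin{proof}
Direct images preserve integrality, by theorems of Deligne and Zheng
(\cite{De}, \cite{Zh}; see \cite[Theorem 2.10]{LZ}). The middle extension
of a lisse sheaf is obtained by direct images and truncations. So it is
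integral if the lisse sheaf is.

List the constituents $\cS_1,\cS_2,\dots$, with multiplicities, by
decreasing dimension of support. Suppose that those preceding $\cS_a$ are
integral. Then the virtual stalks of $\sum_{i\ge a}[\cS_i]$ involve only
integral eigenvalues. At a general closed point of the support of
$\cS_a$, only terms with the same support contribute to this sum. They
all sit in the same degree, so nothing cancels. Hence $\cS_a$ is integral
on a dense open subset of its support, and therefore everywhere.
\end{proof}

\begin{cor}\label{cor:support}
Suppose that $\gon(C)>\frac45g+22$, and let $j=\lceil g/10\rceil+1$. Then
the support of $W_{r-j}\cQ_d$ has dimension at most $\frac35g+\frac32$.
\end{cor}

\begin{proof}
Let $\Sigma$ be a component of the support of $\Gr^W_{r-j'}\cQ_d$ for some
$j'\ge j$, and let $G$ be given by Theorem \ref{thm:weights}. Then
$h^0(2G)\ge\frac g{10}+2$. If $\Cliff(2G)\ge\frac3{10}g-1$, we get
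\[
\dim\Sigma\le r-j-\Cliff(2G)\le\tfrac35g-1 .
\]
Otherwise Proposition \ref{prop:clifford} shows that $c=h^0(K-2G)$ is
less than $\frac g{10}+2$. Then
\[
g-b=c+\tfrac12\Cliff(2G)<\tfrac14g+\tfrac32 .
\]
By Proposition \ref{prop:double} and Corollary \ref{cor:h},
$\dim\Sigma\le g-b+\frac7{20}g<\frac35g+\frac32$.
\end{proof}

\section{Counting rational points}\label{sec:count}

\subsection{Betti numbers}
We need a bound which applies to all quotients of $\cQ_d$. We use generic
linear sections, as in \cite{SFFK}, and specialization from a smooth
variety, as in \cite{WZ}.

For a complex $\cF$ on $\PP^r$ let $\cF_i$ be the restriction of
$\cF[-i]$ to a geometric generic linear subspace of codimension $i$, and
put $\cF_i=0$ for $i>r$. The functor $\cF\mapsto\cF_i$ is exact on
perverse sheaves, because the universal linear subspace is smooth over
$\PP^r$.

\begin{prop}\label{prop:betti}
If $g/2\le d\le g-1$, every perverse quotient $\cG$ of $\cQ_d$ satisfies
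$B(\cG)\le16g^4\cdot15^g$.
\end{prop}

\begin{proof}
We work over $\bar k$. Put $d'=2g-1-d$ and fix a point $z\in C$. Lift $C$
to a curve over the Witt ring $W(\bar k)$, and consider the addition map
\[
C_d\times C_{d'}\longrightarrow C_{2g-1}\longrightarrow\Pic^{2g-1}
\]
of the lifted curve. The first arrow is finite and flat, and the second
is a $\PP^r$-bundle. The $W(\bar k)$-points of $\Pic^{2g-1}$ which lift
$K+z$ are Zariski dense in the generic fiber. By generic smoothness we
can choose one whose preimage $\cY\subset C_d\times C_{d'}$ has smooth
generic fiber $\cY_\eta$. The scheme $\cY$ is a flat local complete
intersection over $W(\bar k)$, with a finite map $\pi$ to $\PP^r$.

The map $(D,E)\mapsto(D,E+z)$ embeds $Y_d$ in the special fiber $\cY_s$,
compatibly with the maps to $|K|\cong|K+z|$. Both schemes are local
complete intersections of dimension $r$. So $\cQ_d$ is a perverse
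quotient of $(\Ql)_{\cY_s}[r]$. By Gabber's theorem the nearby cycles
$\Psi(\Ql[r])$ and the vanishing cycles of $\Ql[r]$ are perverse
(\cite[\S4]{Il}). Hence $(\Ql)_{\cY_s}[r]$ is a subobject of
$\Psi(\Ql[r])$. Putting $\cF=\pi_*(\Ql)_{\cY_\eta}[r]$, we conclude that
$\pi_*\cG$ is a subquotient of the perverse sheaf $\Psi\cF$.

We claim that $B((\Psi\cF)_i)\le B(\cF_i)$ for all $i$. Let $\mathcal H$
be the complex on the generic fiber of the Grassmannian of subspaces of
codimension $i$ whose stalks are the cohomology of $\cF$ on these
subspaces. Nearby cycles commute with smooth pullback and proper direct
image. So $\Psi\mathcal H$ is the corresponding complex for $\Psi\cF$.
The Grassmannian is smooth over $W(\bar k)$. Its Milnor fiber at the
generic point of the special fiber is thus the spectrum of a henselian
valued field with divisible value group and separably closed residue
field. The absolute Galois group of this field is a pro-$p$ group.
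Therefore the cohomology of the generic stalk of $\Psi\mathcal H$ is the
space of invariants of that group in the cohomology of the generic stalk
of $\mathcal H$. This proves the claim.

Applying Lemma \ref{lemma:sections} below twice, and then Lemma
\ref{lemma:euler}, we obtain
\[
B(\cG)\le4g^2\max_iB((\Psi\cF)_i)\le4g^2\max_iB(\cF_i)
\le16g^4\max_i|\chi(\cF_i)|\le16g^4\cdot15^g. \qedhere
\]
\end{proof}

\begin{lemma}\label{lemma:sections}
Let $\cG$ be a subquotient of a perverse sheaf $\cF$ on $\PP^r$ over an
algebraically closed field. Then
$B(\cG_i)\le4(r+1)^2\max_a|\chi(\cF_a)|$ for all $i$.
\end{lemma}

\begin{proof}
Put $e_a(\cG)=\chi(\cG_a)+2\chi(\cG_{a+1})+\chi(\cG_{a+2})$. Let $H$ and
$H'$ be independent generic hyperplanes. Let $\cG'$ be the extension by
zero of the restriction of $\cG$ to $\PP^r\setminus H$. By Beilinson's
lemma (\cite[3.3]{Be}), $H^*(\PP^r\setminus H',\cG')$ is concentrated in
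degree $0$. The cohomology of $\cG'$ with supports in $H'$ is, up to a
twist, that of $\cG'_1[-1]$. So the dimension of
$H^0(\PP^r\setminus H',\cG')$ is $\chi(\cG')+\chi(\cG'_1)=e_0(\cG)$, and
\[
e_0(\cG)\ge0,\qquad B(\cG')\le e_0(\cG)+B(\cG'_1),\qquad
B(\cG)\le B(\cG')+B(\cG_1).
\]
The same applies to each $\cG_a$. By induction on $r$ we get
\[
B(\cG_i)\le\sum_{a=i}^r(a-i+1)\,e_a(\cG).
\]
The function $e_a$ is additive and nonnegative on perverse sheaves. Hence
$e_a(\cG)\le e_a(\cF)\le4\max_{a'}|\chi(\cF_{a'})|$.
\end{proof}

\begin{lemma}\label{lemma:euler}
For the sheaf $\cF$ in the proof of Proposition \ref{prop:betti} we have
$|\chi(\cF_i)|\le15^g$.
\end{lemma}

\begin{proof}
We are in characteristic zero. Let $x$ and $x'$ be the classes, on $C_d$
and on $C_{d'}$, of the divisors which contain a given point. Let
$\theta$ and $\theta'$ be the pullbacks of the theta class. The
hyperplane class on $\cY_\eta$ is $\zeta=x+x'$, the normal bundle of
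$\cY_\eta$ is trivial, and its generic linear sections are smooth.
Therefore
\[
\pm\chi(\cF_i)=\int_{\cY_\eta}c(T_{C_d})\,c(T_{C_{d'}})
\Bigl(\frac{\zeta}{1+\zeta}\Bigr)^i .
\]
By \cite{Mac} (see \cite[VII.5]{ACGH}),
$c(T_{C_d})=(1+x)^{d-g+1}e^{-\theta/(1+x)}$, and likewise for $d'$.

By Poincar\'e's formula the direct image of $x^a$ in $\Pic^d$ is
$\theta^w/w!$, where $w=g-d+a$; it is zero if $w<0$. Put also
$w'=g-d'+a'$. Since $\int\theta^g=g!$, we have
\[
\int_{\cY_\eta}x^a{x'}^{a'}\frac{\theta^v}{v!}\frac{{\theta'}^{v'}}{v'!}
=\frac{g!}{v!\,v'!\,w!\,w'!}
\]
if $v,v',w,w'$ are nonnegative with sum $g$, and the integral vanishes
otherwise. Up to sign, this term is multiplied by the coefficient of
$x^a{x'}^{a'}$ in
\[
(1+x)^{d-g+1-v}(1+x')^{d'-g+1-v'}\Bigl(\frac{x+x'}{1+x+x'}\Bigr)^i .
\]
We have $a+a'=w+w'-1$ and $|d-g+1|+|d'-g+1|\le g$. Cauchy's estimate on
$|x|=|x'|=\frac14$ bounds the coefficient by $4^{w+w'}(4/3)^{g+v+v'}$.
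The multinomial theorem now gives
\[
|\chi(\cF_i)|\le\Bigl(\frac43\Bigr)^g\Bigl(4+4+\frac43+\frac43\Bigr)^g
=\Bigl(\frac{128}9\Bigr)^g<15^g . \qedhere
\]
\end{proof}

\subsection{The trace formula}
We now compare Propositions \ref{prop:points} and \ref{prop:lefschetz}.
The use of Lefschetz and duality up to the dimension of a bad locus
follows Katz's appendix to \cite{Ho}. Here the singular locus is replaced
by the support of a step of the weight filtration.

\begin{prop}\label{prop:count}
Suppose that $g\ge30$, $q\ge256$, $g/2\le d\le g-1$ and $\gon(C)>d$. Let
$j\ge1$ and $\sigma\ge0$ be integers such that the support of
$W_{r-j}\cQ_d$ has dimension at most $\sigma$. Then
\[
d\le\frac{g+1+\sigma+j}2+\frac{5g}{\log_2q}.
\]
\end{prop}

\begin{proof}
Let $\cG=\cQ_d/W_{r-j}\cQ_d$. It agrees with $\Ql[r]$ on the smooth
locus, which contains $Y_d(k)$ by Proposition \ref{prop:points}. The
trace formula for the Verdier dual of $\cG$ therefore reads
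\begin{equation}\label{eq:trace}
q^{-r}\,\#Y_d(k)=\sum_i(-1)^i\Tr(\Frob^{-1}\mid H^{i-r}(Y_d,\cG)).
\end{equation}
Put
\[
A=q^{-d}\,\#C_d(k)=\sum_i(-1)^i\Tr(\Frob^{-1}\mid H^i(C_d)).
\]
By Proposition \ref{prop:points} the left side of \eqref{eq:trace} is
$A\sum_{v=0}^{g-d-1}q^{-v}$.

We split the right side at $t=g-2-\sigma$. The perverse sheaf
$W_{r-j}\cQ_d$ has no cohomology in degrees below $-\sigma$. Hence
$H^{i-r}(Y_d,\cG)=H^i(Y_d)$ for $i<t$, and these groups are given by
Proposition \ref{prop:lefschetz}. Summing the formula of that proposition
over all $i$ would give $A\sum_{v\ge0}q^{-v}$. The terms with $i\ge t$ in
this series contribute at most
\[
2q^{-t/2}\dim H^*(C_d)
=2q^{-t/2}\sum_{a\le d}\binom{2g}{a}(d-a+1)\le2g\,4^g\,q^{-t/2}
\]
in absolute value.

The sheaf $\cG$ has weights $\ge r-j+1$. So for $i\ge t$ the group
$H^{i-r}(Y_d,\cG)$ has weights $\ge t-j+1$. By Proposition
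\ref{prop:betti} the terms with $i\ge t$ in \eqref{eq:trace} contribute
at most $16g^4\,15^g\,q^{-(t-j+1)/2}$ in absolute value.

Subtracting the two sides, we find
\[
A\,q^{-(g-d)}\le A\sum_{v\ge g-d}q^{-v}
\le18g^4\,15^g\,q^{-(g-1-\sigma-j)/2}.
\]

It remains to bound $A$ from below. Every point of $C(\F_{q^d})$ gives a
rational divisor of degree $d$, the sum of its first $d$ Frobenius
iterates. Each divisor arises at most $d$ times. Since
$q^{d/2}\ge4^g\ge4g$, Weil's bound gives $\#C(\F_{q^d})\ge q^d/2$. Thus
$A\ge1/(2g)$, and
\[
q^{(2d-g-1-\sigma-j)/2}\le36g^5\,15^g\le2^{5g},
\]
where the last inequality uses $g\ge30$. The proposition follows by
taking logarithms.
\end{proof}

\subsection{The gonality}\label{sec:gonality}
We can now prove the bound announced in the introduction.

\begin{thm}\label{thm:main}
Let $C$ be a smooth projective geometrically connected curve of genus $g$
over $\F_q$. Then
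\[
\gon(C)\le\Bigl(\frac{17}{20}+\frac5{\log_2q}\Bigr)g+22 .
\]
\end{thm}

\begin{proof}
If $g<30$ or $q<256$, this follows from $\gon(C)\le g+1$. We may also
assume that $\gon(C)>\frac45g+22$. Put $d=\min(\gon(C)-1,\,g-1)$, so that
$d\ge g/2$ and $d<\gon(C)\le d+2$. By Corollary \ref{cor:support},
Proposition \ref{prop:count} applies with
\[
j=\lceil g/10\rceil+1,\qquad
\sigma=\bigl\lfloor\tfrac35g+\tfrac32\bigr\rfloor .
\]
Since $\sigma+j<\frac7{10}g+\frac72$, we get
$d\le\frac{17}{20}g+\frac94+5g/\log_2q$.
\end{proof}

\begin{cor}
For every $q\ge2^{34}$, the gonality of curves of genus $g$ over $\F_q$
is at most $cg+22$ with a constant $c<1$ independent of $g$ and $q$. If
$q\ge2^{40}$ and $g>880$, no curve of genus $g$ over $\F_q$ has gonality
$g$.
\end{cor}

For a general curve the variety $Y_d$ is smooth, and the argument gives
the expected slope.

\begin{thm}\label{thm:petri}
Suppose that $g\ge4$ and that no line bundle $L$ on $C_{\bar k}$ satisfies
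both $h^0(L)\ge2$ and $h^0(K-2L)>0$. This holds, for example, if $C$ is
Petri general. Then
\[
\frac g2+1\le\gon(C)\le\Bigl(\frac12+\frac5{\log_2q}\Bigr)g+22 .
\]
\end{thm}

\begin{proof}
The hypothesis holds for Petri general curves by the base point free
pencil trick. If $h^0(L)\ge2$, then $h^0(2L)\ge3$, and Riemann--Roch
gives $h^0(K-2L)\ge g+2-2\deg L$. This proves the lower bound.

For the upper bound we may again assume that $g\ge30$ and $q\ge256$, and
we define $d$ as above. For $(D,E)\in Y_d$ the class $K-2\gcd(D,E)$ is
effective, so $h^0(\gcd(D,E))=1$. By Proposition \ref{prop:points} the
variety $Y_d$ is smooth. Hence $W_{r-1}\cQ_d=0$, and Proposition
\ref{prop:count} applies with $j=1$ and $\sigma=0$.
\end{proof}

\end{document}
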